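\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tor}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Ex}{\mathbb E}

\begin{document}
\title{Twisted $M_d$-multipliers and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Xiong characterized amenability of a second countable locally compact group $G$ with a 2-cocycle $\sigma$ by the equality of the twisted Fourier-Stieltjes space $B(G,\sigma)$ with a space of completely bounded multipliers. That space is the first term of a chain $M_2(G,\sigma)\supseteq M_3(G,\sigma)\supseteq\cdots\supseteq B(G,\sigma)$. We prove that $M_3(G,\sigma)=B(G,\sigma)$ already forces amenability, for every locally compact group and every twist. This is optimal, since $M_4(G,\sigma)=B(G,\sigma)$ holds for a non-amenable example. We also show that every non-amenable group has a completely bounded twisted multiplier which is not a coefficient of any uniformly bounded $\sigma$-representation, and we extend the recent solution of Dixmier's problem to twisted discrete groups and to inner amenable groups.
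\end{abstract}

\maketitle

\section{Introduction}

Amenability of a locally compact group $G$ can be recognized from the multipliers of its Fourier algebra $A(G)$. Every element of the Fourier-Stieltjes algebra $B(G)$ is a completely bounded multiplier, and an amenable group has no other multipliers. For bounded multipliers the converse was proved by Nebbia \cite{Neb} in the discrete case and by Losert \cite{Los} in the non-discrete case. The completely bounded version comes from Bo\.zejko \cite{Boz} and from unpublished work of Fendler, Losert and Ruan. Lee and Xiong carried this theory over to projective representations. Their main result \cite[Theorems 6.3 and 6.5]{LX} says that a second countable group $G$ with a 2-cocycle $\sigma$ is amenable if and only if $B(G,\sigma)=M_{cb}(A(G),A(G,\sigma))$.

The completely bounded multipliers are the continuous functions $\varphi$ for which $\varphi(x_1x_2)$ factors through a Hilbert space. By factoring $\varphi(x_1\cdots x_d)$ instead, Pisier \cite{Pis} obtained smaller spaces $M_d(G)$, which Battseren \cite{Bat} defined for locally compact groups. They all contain the space $UB(G)$ of coefficients of uniformly bounded representations. Pisier asked whether $M_3(G)=B(G)$ implies amenability, and he noted that no group was known for which the chain first reaches $B(G)$ at a finite $d>2$. These questions belong to the circle of Dixmier's problem, which asks whether a group is amenable once all its uniformly bounded representations are unitarizable. For discrete groups Dixmier's problem was recently solved in a preprint of OpenAI \cite{OA1}. Together with the solution of Kadison's similarity problem in \cite{OA2}, this gives $M_d(G)\ne B(G)$ for all $d$ when $G$ is discrete and non-amenable. For general locally compact groups, with or without twisting, we know of no result beyond $d=2$.

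Our goal is to find how far the theorem of Lee and Xiong extends along the twisted chain
$$M_{cb}(A(G),A(G,\sigma))=M_2(G,\sigma)\supseteq M_3(G,\sigma)\supseteq M_4(G,\sigma)\supseteq\cdots\supseteq UB(G,\sigma)\supseteq B(G,\sigma).$$
It extends by exactly one step. We prove that \emph{$G$ is amenable if and only if $M_3(G,\sigma)=B(G,\sigma)$}, with no countability assumption (Theorem \ref{thm-main}). This answers Pisier's question for all locally compact groups, and the proof uses neither \cite{OA1} nor \cite{OA2}. We then give \emph{a non-amenable group with a continuous 2-cocycle such that $M_4(G,\sigma)=B(G,\sigma)$} (Theorem \ref{thm-example}). All its uniformly bounded $\sigma$-representations are unitarizable, so the twisted form of Dixmier's problem has a negative answer.

The theorem of Lee and Xiong can also be strengthened by enlarging $B(G,\sigma)$. Haagerup showed that $M_2(G)\neq UB(G)$ for non-abelian free groups. His proof appears in \cite{Ste}, where Steenstrup treats rank one simple Lie groups and $PGL_2(\mathbb Q_q)$. Pisier \cite{Pis} showed that all the spaces $M_d$ of a non-abelian free group are distinct, and Vergara \cite{Ver} extended this to groups containing such a subgroup. We prove that $M_2(G,\sigma)\ne UB(G,\sigma)$ for \emph{every} non-amenable group (Theorem \ref{thm-UB}). Finally, we adapt the construction of \cite{OA1} to show that the behavior of our example is impossible for twisted discrete groups and for untwisted inner amenable groups (Theorem \ref{thm-Dixmier}).

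The proof of the main theorem rests on a family of $D$ vectors in the regular representation with two properties. They behave like a column of matrix units, so that a combination of their coefficients has norm about $\sqrt D$ in $B(G,\sigma)$. Their left translates stay almost entirely in $D$ fixed disjoint subsets of $G$, so that the same combination has norm about $1$ in $M_3(G,\sigma)$. The subsets come from a boundary of $G$.

\medskip
\textbf{Organization.} Section \ref{sec-prelim} recalls twists, standard forms and boundaries, and Section \ref{sec-mult} introduces the spaces $M_d(G,\sigma)$. The main theorem is proved in Section \ref{sec-amen} and shown to be sharp in Section \ref{sec-example}. Section \ref{sec-UB} deals with uniformly bounded representations and ends with the questions we leave open.

\section{Preliminaries}\label{sec-prelim}

\subsection{Twists and twisted function spaces}
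A \emph{twist} $\sigma$ on a locally compact group $G$ is a central extension $1\to\tor\to E\to G\to1$ of locally compact groups. A Borel 2-cocycle on a second countable group gives the twist $E=G_\sigma$ of \cite[Section 3]{LX}, and a function $\varphi$ on $G$ then corresponds to $(s,z)\mapsto z\varphi(s)$. We let $E$ act on $G$ and on $G$-spaces through the quotient map. Note that $G$ is amenable if and only if $E$ is.

A \emph{$\sigma$-representation} is a strongly continuous representation $\pi$ of $E$ on a Hilbert space with $\pi(z)=z1$ for $z\in\tor$. We put $|\pi|=\sup_x\|\pi(x)\|$. The coefficients of the unitary $\sigma$-representations form the Banach space $B(G,\sigma)$, with its usual norm $\|\cdot\|_B$. The coefficients of those with $|\pi|<\infty$ form $UB(G,\sigma)$. Let
$$H=\{\xi\in L^2(E):\xi(zx)=\bar z\xi(x)\text{ for }z\in\tor\},\qquad \lambda(g)\xi(x)=\xi(g^{-1}x),\qquad \cM=VN(G,\sigma)=\lambda(E)''.$$
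The predual $A(G,\sigma)=\cM_*$ embeds isometrically in $B(G,\sigma)$. For $\xi\in H$ we regard $|\xi|$ as a function on $G$, with $\|\xi\|^2=\int_G|\xi|^2$, so that supports are subsets of $G$. Bounded measurable functions on $G$ act on $H$ by multiplication, and $\lambda(g)1_Q\lambda(g)^*=1_{gQ}$.

\subsection{Standard forms}
As a central summand of $VN(E)$, the algebra $\cM$ is in standard form on $H$ \cite{Haa}. The conjugation $J$ satisfies $J\lambda(g)J=\rho(g)$, where $\rho(g)\xi(x)=\Delta(g)^{1/2}\xi(xg)$. In any standard form, a positive normal functional $\omega$ is given by a unique vector $\xi_\omega$ of the positive cone, and
\begin{equation}\label{eq-PS}
\|\xi_\omega-\xi_{\omega'}\|^2\le\|\omega-\omega'\|.
\end{equation}
For $\omega\in\cM_*^+$ we write $g\omega=\omega(\lambda(g)^*\cdot\lambda(g))$. Then $\xi_{g\omega}=\lambda(g)\rho(g)\xi_\omega$. The following inequality goes back to Bures \cite{Bur}.

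\begin{lem}\label{lem-Bures}
Let $\omega,\omega'$ be the functionals on a von Neumann algebra $\cN\subseteq B(\Hi)$ given by vectors $\Xi,\Xi'\in\Hi$. There is a contraction $y\in\cN'$ with $\|y\Xi-\Xi'\|^2\le\|\omega-\omega'\|$.
\end{lem}
\begin{proof}
Let $V,V':L^2(\cN)\to\Hi$ be the $\cN$-linear partial isometries with initial spaces $\overline{\cN\xi_\omega}$ and $\overline{\cN\xi_{\omega'}}$ such that $V\xi_\omega=\Xi$ and $V'\xi_{\omega'}=\Xi'$. For $y=V'V^*$ we have $y\Xi-\Xi'=V'(\xi_\omega-\xi_{\omega'})$, and \eqref{eq-PS} applies.
\end{proof}

\subsection{Boundaries}
A compact Hausdorff $G$-space $X$ is a \emph{boundary} if the weak$^*$ closure of the orbit of every Radon probability measure on $X$ contains all point masses. In particular $X$ is minimal. Every non-amenable group has a boundary with more than one point \cite{Fur,Gla}. Such a boundary has no invariant probability measure, so it is infinite.

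\section{Twisted multiplier spaces}\label{sec-mult}

\begin{defn}
For $d\ge2$ and $F:E^d\to\mathbb C$, let $\|F\|_{(d)}$ be the infimum of $\prod_i\sup_x\|\alpha_i(x)\|$ over all factorizations
\begin{equation}\label{eq-fact}
F(x_1,\dots,x_d)=\alpha_1(x_1)\cdots\alpha_d(x_d),\qquad \alpha_i:E\to B(\Hi_i,\Hi_{i-1}),
\end{equation}
where the $\Hi_i$ are Hilbert spaces and $\Hi_0=\Hi_d=\mathbb C$. The space $M_d(G,\sigma)$ consists of the continuous $\varphi:E\to\mathbb C$ such that $\varphi(zx)=z\varphi(x)$ for $z\in\tor$ and
$$\|\varphi\|_{M_d}:=\|(x_1,\dots,x_d)\mapsto\varphi(x_1\cdots x_d)\|_{(d)}<\infty.$$
\end{defn}

Direct sums show that $\|\cdot\|_{(d)}$ is countably subadditive, so $M_d(G,\sigma)$ is a Banach space. Clearly $UB(G,\sigma)\subseteq M_{d+1}(G,\sigma)\subseteq M_d(G,\sigma)$. If two of the Banach spaces $B(G,\sigma)$ and $M_d(G,\sigma)$, $d\geq2$, coincide, then their norms are equivalent by the open mapping theorem.

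\begin{rem}\label{rem-basic}
(1) For second countable $G$, the space $M_2(G,\sigma)$ is $M_{cb}(A(G),A(G,\sigma))$, by \cite[Theorem 5.3]{LX}.

(2) When factoring an element of $M_d(G,\sigma)$ we may take $\alpha_1$ and $\alpha_d$ weakly continuous, as in \cite{Bat}. Indeed, compose $\alpha_1$ with the projection onto the closed span of the vectors $\alpha_2(x_2)\cdots\alpha_d(x_d)$, and then treat $\alpha_d$ in the same way.

(3) If $G$ is amenable, then $M_2(G,\sigma)=B(G,\sigma)$. This follows from $M_2(E)=B(E)$ (see \cite{BF,dCH}) by passing to the subspace of a unitary representation on which each $z\in\tor$ acts as $z1$.
\end{rem}

\section{Amenability and the third multiplier space}\label{sec-amen}

By Remark \ref{rem-basic} (3), all the spaces of Section \ref{sec-mult} coincide for amenable groups. Our main result is the following converse.

\begin{thm}\label{thm-main}
Let $\sigma$ be a twist on a locally compact group $G$. Then $G$ is amenable if and only if $M_3(G,\sigma)=B(G,\sigma)$. More precisely, if $G$ is not amenable, then for every $D\in\mathbb N$ there is a compactly supported $\varphi\in A(G,\sigma)$ with $\|\varphi\|_{M_3}\le2$ and $\|\varphi\|_B\ge\sqrt D/2$.
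\end{thm}

We prepare the proof in the next two subsections.

\subsection{Vectors with almost orthogonal translates}

\begin{defn}
A unit vector $\xi\in H$ is \emph{$\eps$-spreading} if the following holds for every finite family $(r_b)_{b\in R}$ in $E$. There are $t_1,\dots,t_n\in E$ and positive contractions $h_s\in\cM$, indexed by $s\in S=\{1,\dots,n\}\times R$, such that the elements $g_{(a,b)}=t_ar_b$ satisfy
\begin{equation}\label{eq-spread}
\|(1-h_s)\lambda(g_s)\xi\|\le\eps\quad(s\in S),\qquad \frac1{|S|^2}\sum_{s,s'\in S}\|h_s\lambda(g_{s'})\xi\|^2\le\eps^2.
\end{equation}
\end{defn}

\begin{lem}\label{lem-spread}
Let $\eps>0$.
\begin{enumerate}
\item If $\cM$ has no normal tracial state, then every unit vector is $\eps$-spreading.
\item If $\cM$ has a normal tracial state and $G$ is not amenable, then some compactly supported unit vector is $\eps$-spreading.
\end{enumerate}
\end{lem}
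\begin{proof}
(1) Let $\omega,\omega'\in\cM_*^+$ and $\kappa>0$. The vector of least norm in the closed convex hull of $\{\xi_{t\omega}:t\in E\}$ defines a functional invariant under $E$. This functional is a normal trace, so the vector is $0$. Hence $\la\xi_{t\omega},\xi_{\omega'}\ra<\kappa^2$ for some $t$, and \eqref{eq-PS} gives $\|t\omega-\omega'\|>\omega(1)+\omega'(1)-2\kappa^2$. The support $q$ of $(t\omega-\omega')_+$ then satisfies
$$(t\omega)(1-q)+\omega'(q)<\kappa^2.$$

Given $\xi$ and $(r_b)$, let $\omega$ be the sum of the vector functionals of the $\lambda(r_b)\xi$. For $a=1,\dots,n$ choose $t_a$ and $q_a$ as above, with $\omega'=\sum_{c<a}t_c\omega$. Every vector $\zeta=\lambda(t_cr_b)\xi$ then satisfies $\|(1-q_c)\zeta\|\le\kappa$, and $\|q_a\zeta\|\le\kappa$ for $a>c$. Put
$$k_a=q_a(1-q_{a+1})\cdots(1-q_n).$$
Applying the factors one at a time, we get $\|k_a\zeta-\zeta\|\le n\kappa$ if $a=c$, and $\|k_a\zeta\|\le n\kappa$ if $a\ne c$. With $h_{(a,b)}=k_a^*k_a$, the two quantities in \eqref{eq-spread} are at most $\sqrt{2n\kappa}$ and $1/n+n^2\kappa^2$. It remains to take $n$ large and then $\kappa$ small.

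(2) Let $\tau$ be a normal tracial state and $p_\tau$ its support, which is central. Suppose that the finite algebra $\cM p_\tau$ has a type I summand. Then $C^*_r(G,\sigma)$ has a non-zero finite dimensional representation, so some finite dimensional unitary representation $\pi$ of $E$ is weakly contained in the regular representation $\lambda_E$. The trivial representation lies in $\pi\otimes\bar\pi$, which is weakly contained in the multiple $\lambda_E\otimes\bar\pi$ of $\lambda_E$. Thus $E$ is amenable, a contradiction. So $\cM p_\tau$ is of type $\mathrm{II}_1$.

Fix $m>4/\eps^2$, split $p_\tau$ into $m$ equivalent orthogonal projections, and let $p$ be one of them. Then $\tau(pc)=\tau(c)/m$ for central $c$. Put $\xi=\sqrt m\,p\,\xi_\tau$ and $h_s=\lambda(g_s)p\lambda(g_s)^*$. The first quantity in \eqref{eq-spread} is $0$. Since $\|h_s\lambda(g_{s'})\xi\|^2=m\tau(h_sh_{s'})$, the second one equals
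$$m\Big\|\frac1n\sum_a\lambda(t_a)q\lambda(t_a)^*\Big\|_{L^2(\tau)}^2,\qquad\text{where } q=\frac1{|R|}\sum_b\lambda(r_b)p\lambda(r_b)^*.$$
For suitable $t_a$, the average inside the norm is arbitrarily close to the element $c$ of least norm in the $L^2$-closed convex hull of the conjugates of $q$. This element is central, and $\tau(cc')=\tau(pc')=\tau(c')/m$ for all central $c'$. Hence $m\tau(c^2)=1/m$, and $\xi$ is $\eps/2$-spreading. By the triangle inequality, any compactly supported unit vector within $\eps/2$ of $\xi$ is $\eps$-spreading.
\end{proof}

\subsection{Disjoint sets from a boundary}

Let $X$ be a boundary of $G$. The averaging in the next lemma is familiar from the study of $C^*$-simplicity; compare \cite{Haa2}.

\begin{lem}\label{lem-sets}
Let $U\subseteq G$, and let $O_1,\dots,O_D\subseteq X$ be non-empty open sets such that the sets $U^{-1}O_j$ are pairwise disjoint. Fix $o\in X$ and define disjoint open sets
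$$Q_j=\{g\in G:g^{-1}o\in U^{-1}O_j\}.$$
For every $\eps>0$ there is a finite family $(r_b)_{b\in R}$ in $E$, with a partition $R=R_1\sqcup\dots\sqcup R_D$ into parts of equal size, such that
\begin{equation}\label{eq-sets}
|\{b\in R_j:xr_bU\not\subseteq Q_j\}|\le\eps|R_j|\qquad(x\in E,\ 1\le j\le D).
\end{equation}
\end{lem}
\begin{proof}
Let $f:X\to[0,1]$ be continuous, zero outside $O_j$, and equal to $1$ at some point. As $X$ is a boundary, for every probability measure $m$ on $X$ there is $r$ with $\int f(r^{-1}p)\,dm(p)>1-\eps$. By the Hahn--Banach theorem, some convex combination of the functions $f(r^{-1}\cdot)$ exceeds $1-\eps$ everywhere on $X$. We may take rational coefficients, with the same denominator for all $j$. This gives families such that, for every $p\in X$, we have $r_b^{-1}p\in O_j$ for all but at most $\eps|R_j|$ indices $b\in R_j$. Now take $p=x^{-1}o$, and note that $r_b^{-1}x^{-1}o\in O_j$ implies $xr_bU\subseteq Q_j$.
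\end{proof}

Since $X$ may be chosen infinite when $G$ is not amenable, the lemma applies to all small enough $U$. In the tracial case we need it for an arbitrary compact $U$. For this we use a variant of the relation between traces and the amenable radical \cite{KR}.

\begin{lem}\label{lem-open}
If $\cM$ has a normal tracial state $\tau$, then the kernel of the action of $G$ on $X$ is open.
\end{lem}
\begin{proof}
The vector $\xi_\tau$ is fixed by every $\lambda(g)\rho(g)$, so the probability measure $d\nu=|\xi_\tau|^2dg$ on $G$ is conjugation invariant. Therefore $p\mapsto\nu*\delta_p$ is a continuous equivariant map from $X$ to the probability measures on $X$. Its range is closed and invariant, so it contains a point mass. By minimality, $\nu*\delta_p$ is a point mass for every $p$. Thus all elements of the support of $\nu$ act on $X$ in the same way. The kernel is then a closed subgroup of positive Haar measure, hence open.
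\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

Below, \emph{random phases} are independent random variables uniformly distributed on $\tor$.

\begin{prop}\label{prop-key}
Let $G$ be non-amenable, $D\in\mathbb N$ and $\delta>0$. There are disjoint open sets $Q_1,\dots,Q_D\subseteq G$, a unit vector $\xi\in H$ and compactly supported vectors $\xi_1,\dots,\xi_D\in H$ such that, for all $i,j$,
\begin{align}
|\la y\xi_j,\xi_i\ra-\delta_{ij}\la y\xi,\xi\ra|&\le\delta\|y\|&&(y\in\cM'),\label{eq-units}\\
\|(1-1_{Q_j})\lambda(x)\xi_j\|&\le\delta&&(x\in E).\label{eq-decode}
\end{align}
\end{prop}
\begin{proof}
Fix an infinite boundary $X$, and fix $\eps>0$ with $D^2(D+2)\eps+D(2\eps)^{1/4}\le\delta$.

\emph{Step 1.} We find a compact set $U$, an $\eps$-spreading vector $\xi$ supported in $U$, and sets $O_j$ as in Lemma \ref{lem-sets}.

Suppose that $\cM$ has no normal tracial state. Take small neighborhoods $O_j$ of $D$ distinct points and a small compact neighborhood $U$ of the identity. By Lemma \ref{lem-spread} (1), any unit vector supported in $U$ will do.

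Otherwise take $\xi$ from Lemma \ref{lem-spread} (2), and let $U$ be its support. By Lemma \ref{lem-open}, the set $U^{-1}$ acts through finitely many homeomorphisms. As $X$ is infinite, there are $D$ points whose images under $U^{-1}$ form disjoint finite sets. Let the $O_j$ be small neighborhoods of these points.

Now take $Q_j$ and $(r_b)$ from Lemma \ref{lem-sets}, and then $g_s$ and $h_s$ satisfying \eqref{eq-spread}. Let $S_j=\{1,\dots,n\}\times R_j$ and $N=|S_j|=|S|/D$. With random phases $w_s$, put
$$\xi_j=N^{-1/2}\sum_{s\in S_j}w_s\lambda(g_s)\xi.$$

\emph{Step 2.} We estimate the left side of \eqref{eq-units}. Let $\tilde\xi_i=N^{-1/2}\sum_{s\in S_i}w_sh_s\lambda(g_s)\xi$. Then $\Ex\|\xi_j\|^2=1$ and $\Ex\|\xi_i-\tilde\xi_i\|^2\le\eps^2$. For $y\in\cM'$ we have
$$\la y\xi_j,\tilde\xi_i\ra=\la y\zeta_{ij},\xi\ra,\qquad\text{where }\ \zeta_{ij}=\frac1N\sum_{s\in S_i,\,s'\in S_j}\bar w_sw_{s'}\lambda(g_s)^*h_s\lambda(g_{s'})\xi.$$
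The terms with $s=s'$ occur only for $i=j$, and their sum is then within $\eps$ of $\xi$. The variables $\bar w_sw_{s'}$ with $s\ne s'$ are orthonormal, so by \eqref{eq-spread} the sum of the other terms has mean square norm at most $D^2\eps^2$. Consequently
$$\Ex\sup_{y\in\cM',\,\|y\|\le1}|\la y\xi_j,\xi_i\ra-\delta_{ij}\la y\xi,\xi\ra|\le\Ex\,\|\xi_j\|\|\xi_i-\tilde\xi_i\|+\Ex\|\zeta_{ij}-\delta_{ij}\xi\|\le(D+2)\eps.$$

\emph{Step 3.} We estimate the left side of \eqref{eq-decode}. The function $f_j=N^{-1}\sum_{s\in S_j}|\lambda(g_s)\xi|^2$ is a probability density on $G$, and $\Ex|\xi_j|^4\le2f_j^2$ pointwise. Applying \eqref{eq-sets} to each $xt_a$, we get $\int_{G\setminus x^{-1}Q_j}f_j\le\eps$ for every $x\in E$. By the Cauchy--Schwarz inequality,
$$\|(1-1_{Q_j})\lambda(x)\xi_j\|^2=\int_{G\setminus x^{-1}Q_j}|\xi_j|^2\le\eps^{1/2}\Big(\int_{\{f_j>0\}}\frac{|\xi_j|^4}{f_j}\Big)^{1/2}.$$
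The right side does not depend on $x$, so $\Ex\sup_x\|(1-1_{Q_j})\lambda(x)\xi_j\|\le(2\eps)^{1/4}$.

The sum of all the suprema in Steps 2 and 3 has expectation at most $\delta$. Hence some choice of phases gives \eqref{eq-units} and \eqref{eq-decode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $G$ be non-amenable, fix $D$, and apply Proposition \ref{prop-key}. Let $\theta=[\theta_{ij}]$ be the $D\times D$ Fourier matrix. It is symmetric, its entries have modulus one, and $D^{-1/2}\theta$ is unitary. Define
$$\varphi(x)=\frac1D\sum_{i,j=1}^D\theta_{ij}\la\lambda(x)\xi_j,\xi_i\ra.$$
This is a compactly supported element of $A(G,\sigma)$. Put $\Xi=(\xi_j)_j\in H^D$. By \eqref{eq-units} we have $|\|\Xi\|^2-D|\le D\delta$.

\emph{The norm in $B(G,\sigma)$.} Let $\cN=(\cM\otimes1)'$, the algebra of $D\times D$ matrices over $\cM'$. It contains the scalar unitary $W=D^{-1/2}[\bar\theta_{ij}]$, and
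$$\varphi(x)=D^{-1/2}\la(\lambda(x)\otimes1)\Xi,W\Xi\ra.$$
By \eqref{eq-units}, the functional on $\cN$ given by $\Xi$ is within $D^2\delta$ of $[y_{ij}]\mapsto\sum_i\la y_{ii}\xi,\xi\ra$. The latter functional is invariant under conjugation by $W$. So the functionals given by $\Xi$ and $W\Xi$ are within $2D^2\delta$ of each other. Lemma \ref{lem-Bures} provides a contraction $y\in\cM$ with $\|(y\otimes1)\Xi-W\Xi\|\le D\sqrt{2\delta}$. Pairing $\varphi$ with $y$ gives
\begin{equation}\label{eq-lower}
\|\varphi\|_B\ge D^{-1/2}\|\Xi\|\big(\|\Xi\|-D\sqrt{2\delta}\big).
\end{equation}

\emph{The norm in $M_3(G,\sigma)$.} On $H^D$ let $Q=\bigoplus_j1_{Q_j}$ and $\Theta(g)=[\theta_{ij}\lambda(g)]$, so that $\|\Theta(g)\|=\sqrt D$. Write
$$D^{-1/2}(\lambda(x)\otimes1)\Xi=u(x)+v(x),$$
with $u(x)$ in the range of $Q$ and $v(x)$ in its kernel. Then $\|u(x)+v(x)\|^2\le1+\delta$, and $\|v(x)\|\le\delta$ by \eqref{eq-decode}. We have
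$$\varphi(x_1x_2x_3)=\la Q\Theta(x_2)Qu(x_3),u(x_1^{-1})\ra+\la\Theta(x_2)v(x_3),(u+v)(x_1^{-1})\ra+\la\Theta(x_2)u(x_3),v(x_1^{-1})\ra.$$
The sets $Q_j$ are disjoint, so $(\zeta_j)_j\mapsto\sum_j\zeta_j$ embeds the range of $Q$ isometrically in $H$. Under this embedding $Q\Theta(g)Q$ becomes
$$\sum_{i,j}\theta_{ij}1_{Q_i}\lambda(g)1_{Q_j}=\Big(\sum_{i,j}\theta_{ij}1_{Q_i\cap gQ_j}\Big)\lambda(g).$$
This is a contraction, because the sets $Q_i\cap gQ_j$ are disjoint. Each of the three terms above has the form \eqref{eq-fact}, and we obtain
\begin{equation}\label{eq-upper}
\|\varphi\|_{M_3}\le1+\delta+2\delta\sqrt{D(1+\delta)}.
\end{equation}
As $\delta\to0$, the bounds in \eqref{eq-lower} and \eqref{eq-upper} tend to $\sqrt D$ and $1$. This proves the last assertion of the theorem. The two norms are therefore inequivalent, so $M_3(G,\sigma)\ne B(G,\sigma)$.
\end{proof}

\section{A non-amenable group and the fourth multiplier space}\label{sec-example}

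Let $\Gamma$ be a countable non-amenable group, acting by shifts on the compact group $K=\tor^\Gamma$, and let $E=K\rtimes\Gamma$. The constant functions form a central copy of $\tor$. We obtain a twist $\sigma$ on the second countable group $G=(K/\tor)\rtimes\Gamma$, which is not amenable since it maps onto $\Gamma$. The subgroup $\{k\in K:k(e)=1\}$ provides a continuous section, so $\sigma$ comes from a continuous 2-cocycle.

\begin{thm}\label{thm-example}
For this pair we have $M_4(G,\sigma)=B(G,\sigma)=A(G,\sigma)$ isometrically. Moreover, every uniformly bounded $\sigma$-representation is similar to a unitary one.
\end{thm}
\begin{proof}
Let $\Omega$ be the set of characters $\chi$ of $K$ with $\chi(z)=z$ on $\tor$. The group $\Gamma$ acts on it by $(\gamma\chi)(k)=\chi(\gamma^{-1}k\gamma)$. The elements of $\Omega$ are the finitely supported functions $\Gamma\to\mathbb Z$ with sum $1$. The stabilizer of such a function is finite, and its order divides the sum. So $\Gamma$ acts freely on $\Omega$, and we can choose $\gamma_\chi\in\Gamma$ with $\gamma_{\gamma\chi}=\gamma\gamma_\chi$. The functions $k\gamma\mapsto\overline{\chi(k)}\,\delta_{\gamma,\gamma_\chi}$, $\chi\in\Omega$, span a subrepresentation of $\lambda$. It is equivalent to the representation $\pi_0$ on $\ell^2(\Omega)$ given by $\pi_0(k\gamma)\delta_\chi=(\gamma\chi)(k)\delta_{\gamma\chi}$.

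Factor $\varphi\in M_4(G,\sigma)$ as in \eqref{eq-fact}, with $\alpha_1$ and $\alpha_4$ weakly continuous, and put
$$u_\chi=\Big(\int_K\overline{\chi(k)}\alpha_1(k)\,dk\Big)\alpha_2(\gamma_\chi)\in\Hi_2^*,\qquad v_\chi=\alpha_3(\gamma_\chi^{-1})\int_K\overline{\chi(k)}\alpha_4(k)\,dk\in\Hi_2.$$
By Bessel's inequality, $(\sum_\chi\|u_\chi\|^2)^{1/2}(\sum_\chi\|v_\chi\|^2)^{1/2}\le\prod_i\sup\|\alpha_i\|$. Since $\gamma_\chi\gamma_{\gamma^{-1}\chi}^{-1}=\gamma$, we have
$$u_\chi v_{\gamma^{-1}\chi}=\int_K\int_K\overline{\chi(k\gamma k'\gamma^{-1})}\,\varphi(k\gamma k')\,dk\,dk'=\int_K\overline{\chi(k)}\varphi(k\gamma)\,dk.$$
The Fourier coefficients of $k\mapsto\varphi(k\gamma)$ vanish outside $\Omega$. Hence
$$\varphi(k\gamma)=\sum_{\chi\in\Omega}\chi(k)\,u_\chi v_{\gamma^{-1}\chi},$$
which is a coefficient of $\pi_0\otimes1$ on $\ell^2(\Omega;\Hi_2)$. Thus $\varphi\in A(G,\sigma)$ and $\|\varphi\|_B\le\|\varphi\|_{M_4}$. The reverse inequality always holds.

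Now let $\pi$ be a $\sigma$-representation with $c=|\pi|<\infty$. Put $P_\chi=\int_K\overline{\chi(k)}\pi(k)\,dk$ and
$$\|v\|_*^2=\sum_{\chi\in\Omega}\|\pi(\gamma_\chi)^{-1}P_\chi v\|^2.$$
Parseval's identity $\sum_\chi\|P_\chi v\|^2=\int_K\|\pi(k)v\|^2dk$ gives $c^{-2}\|v\|\le\|v\|_*\le c^2\|v\|$. This Hilbert norm is invariant under $\pi$, since $P_\chi\pi(k)=\chi(k)P_\chi$ and $P_\chi\pi(\gamma)=\pi(\gamma)P_{\gamma^{-1}\chi}$.
\end{proof}

\begin{rem}
By Theorems \ref{thm-main} and \ref{thm-example}, the chain $M_d(G,\sigma)$ of this example reaches $B(G,\sigma)$ exactly at $d=4$. The equality $B(G,\sigma)=A(G,\sigma)$ also gives $C^*(G,\sigma)=C^*_r(G,\sigma)$, so the converse left open in \cite[Remark 6.2]{LX} is false. That was first shown by Buss, Echterhoff and Willett \cite{BEW}, using $PSL(2,\mathbb C)$.
\end{rem}

\section{Amenability and uniformly bounded representations}\label{sec-UB}

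The example shows that $UB(G,\sigma)=B(G,\sigma)$ does not characterize amenability. The equality of $UB(G,\sigma)$ with the other end of the chain does.

\begin{thm}\label{thm-UB}
If $G$ is not amenable, then $M_d(G,\sigma)\ne M_2(G,\sigma)$ for some $d$, and $d=3$ works when $G$ is not discrete. Consequently, $G$ is amenable if and only if $M_2(G,\sigma)=UB(G,\sigma)$.
\end{thm}

We treat discrete and non-discrete groups separately. We will use the following form of Kesten's criterion. A finite family in $G$ is \emph{symmetric} if it is invariant under inversion, counting multiplicities.

\begin{lem}\label{lem-h}
If $G$ is not amenable, there are $\beta<1$, a symmetric family $s_1,\dots,s_L$ in $G$ and a measurable function $h:G\to(0,\infty)$ such that
\begin{equation}\label{eq-h}
\frac1L\sum_{j=1}^Lh(xs_j)\le\beta h(x)\qquad\text{almost everywhere.}
\end{equation}
The family of all products of $\ell$ terms has the same property, with $(L^\ell,\beta^\ell)$ in place of $(L,\beta)$.
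\end{lem}
\begin{proof}
Consider the averages $P$ of the right translations over finite symmetric sets containing $e$, acting on $L^2$ of the right Haar measure. If they all had norm one, almost invariant vectors would give an invariant mean on $L^\infty(G)$. So $\|P\|<\beta<1$ for one of them. Let $G_0$ be an open $\sigma$-compact subgroup containing the finite set, and let $f\in L^2(G_0)$ be strictly positive. Put $h=\sum_{k\ge0}\beta^{-k}P^kf$ on $G_0$, and copy it to the other cosets by left translations. Then $Ph\le\beta h$, and the last statement follows by iteration.
\end{proof}

\subsection{Proof of Theorem \ref{thm-UB}: discrete case}
Take a family as in Lemma \ref{lem-h}, and fix $d\ge3$ with $L\beta^d<1$. We will find $\varphi$ with
\begin{equation}\label{eq-discrete}
\|\varphi\|_{M_2}\le2\beta^{d/2}\qquad\text{and}\qquad\|\varphi\|_{M_d}\ge2^{-d/2}L^{-1/2}.
\end{equation}
Applied to the products of $\ell$ terms, with the same $d$, this gives a ratio of norms at least $2^{-1-d/2}(L\beta^d)^{-\ell/2}$. The ratio tends to infinity with $\ell$, as required.

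Fix a section $g\mapsto\tilde g$ of $E\to G$. Let $\nu$ be the distribution of the product of $d$ independent, uniformly chosen members of the family. Let $\theta$ be the $L\times L$ Fourier matrix. With random phases $w_{i,j}$, define
$$\Lambda(\psi)=L^{-(d+1)/2}\sum_{j_1,\dots,j_d}w_{1,j_1}\cdots w_{d,j_d}\,\theta_{j_1j_2}\cdots\theta_{j_{d-1}j_d}\,\psi(\tilde s_{j_1}\cdots\tilde s_{j_d}),\qquad\psi\in M_d(G,\sigma).$$
Insert a factorization \eqref{eq-fact} of $\psi$. Then $\Lambda(\psi)$ is a product of the diagonal matrices $\mathrm{diag}_j(w_{i,j}\alpha_i(\tilde s_j))$, separated by the unitary $L^{-1/2}\theta$, with a scalar unit vector at each end. Hence $|\Lambda(\psi)|\le\|\psi\|_{M_d}$.

Write $\Lambda(\psi)=\sum_gf(g)\psi(\tilde g)$. Each $f(g)$ is a $d$-linear form in the phases, and $\Ex|f(g)|^2=\nu(g)/L$. Iterating the inequality $\Ex|\sum a_jw_j|^4\le2(\sum|a_j|^2)^2$ gives $\Ex|f(g)|^4\le2^d(\Ex|f(g)|^2)^2$. By H\"older's inequality, $\Ex|f(g)|\ge2^{-d/2}(\nu(g)/L)^{1/2}$. Thus $\sum_g\nu(g)^{1/2}|f(g)|\ge2^{-d/2}L^{-1/2}$ for some choice of phases. Choose $\varphi$ with $|\varphi(\tilde g)|=\nu(g)^{1/2}$ and $f(g)\varphi(\tilde g)\ge0$. This gives the second estimate in \eqref{eq-discrete}.

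The first one is the Littlewood function estimate used by Bo\.zejko \cite{Boz}; see also \cite[Section 2]{Pis}. Split the kernel $\varphi(\tilde x^{-1}\tilde y)$ on $G\times G$ according to whether $h(y)\ge h(x)$ or $h(y)<h(x)$. The rows of the first part satisfy
$$\sum_{y:\,h(y)\ge h(x)}\nu(x^{-1}y)\le\sum_g\nu(g)\frac{h(xg)}{h(x)}\le\beta^d.$$
Since $\nu$ is symmetric, the columns of the second part satisfy the same bound. So each part factors through $\ell^2(G)$ with constant $\beta^{d/2}$, which proves \eqref{eq-discrete}. \qed

\subsection{Proof of Theorem \ref{thm-UB}: non-discrete case}
Following an idea of Losert \cite{Los}, we add functions living at very different scales. Fix a compact symmetric neighborhood $V$ of the identity of $E$, and write $|\cdot|$ for the left Haar measure.

\emph{Step 1.} Given $D$ and $\eps$, apply Lemma \ref{lem-sets} to an infinite boundary. Take the $O_j$ and the compact identity neighborhood $U$ so small that even the sets $UU^{-1}O_j$ are disjoint. Then each set $yU$ meets at most one $Q_j$. Enumerate the family as $r_1,\dots,r_L$, and put $q_i=1_{Q_j}$ for $i\in R_j$. For unit vectors $\zeta_i$ supported in $U$ and $w_i\in\tor$, let
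$$\varphi_i(x)=\la\lambda(x)\zeta_i,\lambda(r_i)\zeta_i\ra,\qquad\varphi=\sum_iw_i\varphi_i.$$
Then
$$\varphi(x^{-1}y)=\sum_iw_i\la q_i\lambda(y)\zeta_i,\lambda(xr_i)\zeta_i\ra+\sum_iw_i\la\lambda(y)\zeta_i,(1-q_i)\lambda(xr_i)\zeta_i\ra.$$
For each $y$, at most $L/D$ of the vectors $q_i\lambda(y)\zeta_i$ are non-zero. For each $x$, at most $\eps L$ of the vectors $(1-q_i)\lambda(xr_i)\zeta_i$ are non-zero, by \eqref{eq-sets}. Hence
\begin{equation}\label{eq-M2}
\|\varphi\|_{M_2}\le L(D^{-1/2}+\eps^{1/2}).
\end{equation}

\emph{Step 2.} Let $\eta=1/(10L)$. We choose $f_1,\zeta_1,f_1',f_2,\zeta_2,f_2',\dots$ in this order. The $f_i$ and $f_i'$ are taken from an approximate identity of $L^1(E)$ consisting of continuous self-adjoint probability densities supported in $V$. We require:
\begin{enumerate}
\item $\|f*f'-f\|_1\le\eta$ whenever the density $f$ was chosen before the density $f'$;
\item $\|\lambda(f_i)\zeta\|\le\eta$ and $\|\lambda(f_i')\zeta-\zeta\|\le\eta$ for $\zeta=\zeta_i$ and for $\zeta=\lambda(r_i)\zeta_i$.
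\end{enumerate}
The choice of $\zeta_i$ is possible because $\lambda(f_i)$ and $\lambda(f_i)\lambda(r_i)$ are Hilbert--Schmidt on the space of vectors supported in $U$. This space is infinite dimensional since $G$ is not discrete.

Put $b_i=f_i'-f_i$. By (1), $\|b_i*b_j\|_1\le4\eta$ for $i\neq j$. For every unitary representation $\pi$ of $E$ we therefore have
\begin{equation}\label{eq-row}
\Big\|\sum_i\pi(b_i)^2\Big\|=\big\|[\pi(b_i)\pi(b_j)]_{i,j}\big\|\le4+4L\eta\le5.
\end{equation}
Define $\Lambda_i(\psi)=\iint b_i(x)\psi(xr_iy)b_i(y)\,dx\,dy$. By (2),
$$\mathrm{Re}\,\Lambda_i(\varphi_i)=\mathrm{Re}\la\lambda(r_i)\lambda(b_i)\zeta_i,\lambda(b_i)\lambda(r_i)\zeta_i\ra\ge1-4\eta-4\eta^2\ge\tfrac12.$$
For random phases, $\Ex\sum_i\bar w_i\Lambda_i(\varphi)=\sum_i\Lambda_i(\varphi_i)$. So we can fix the $w_i$ in such a way that $\sum_i|\Lambda_i(\varphi)|\ge L/2$.

\emph{Step 3.} Factor $\varphi(x_1x_2x_3)$ as in \eqref{eq-fact}, with $\alpha_1,\alpha_3$ weakly continuous and bounded by $1$, and with $\alpha_2$ bounded by $c$. The functions
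$$F_i(v)=\int b_i(x)\alpha_1(xv)\,dx,\qquad F_i'(v)=\int b_i(y)\alpha_3(vy)\,dy$$
are norm continuous. Writing $xr_iy=(xv)(v^{-1}r_iv'^{-1})(v'y)$, we get $|\Lambda_i(\varphi)|\le c\|F_i(v)\|\|F_i'(v')\|$ for all $v,v'\in V$.

Apply \eqref{eq-row} for the left regular representation of $E$ to the coordinates of $1_{V^2}\alpha_1$. This gives $\sum_i\int_V\|F_i\|^2\le5|V^2|$. The right regular representation gives the same bound for the $F_i'$ with respect to the right Haar measure, which agrees with the left one on the symmetric sets $V$ and $V^2$. Averaging over $v,v'$ and using the Cauchy--Schwarz inequality, we obtain $\sum_i|\Lambda_i(\varphi)|\le5c|V^2|/|V|$. Therefore
$$\|\varphi\|_{M_3}\ge\frac{|V|}{10|V^2|}\,L.$$
Since $D$ and $\eps$ in \eqref{eq-M2} are arbitrary, the two norms are inequivalent. \qed

\subsection{Twisted algebras with an invariant state}

Call a state on $VN(G,\sigma)$, not necessarily normal, \emph{invariant} if it is invariant under conjugation by every $\lambda(g)$. For discrete $G$ the canonical trace is such a state. If $\sigma$ is trivial and $G$ is inner amenable, then $L^2(G)$ has a net of almost conjugation invariant unit vectors \cite{LR}, and a cluster point of their vector states is invariant.

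\begin{thm}\label{thm-Dixmier}
Suppose that $VN(G,\sigma)$ has an invariant state and that $G$ is not amenable. For every $\eps>0$ there is a $\sigma$-representation $\pi$ with $|\pi|\le1+\eps$ which is not similar to a unitary one.
\end{thm}

The operators in the proof are those of \cite{OA1}. We only replace the estimate of their distance to the commutant, which relies on discreteness there. We use the following upper restricted isometry bound (see \cite{BDDW}, and \cite[Section 4]{OA1} for these constants). For integers $n\ge2$, $r\ge1$ and $k=\lceil2r\log(2n)\rceil$, there are rank one projections $P_1,\dots,P_n$ on $\mathbb C^k$ such that $\|\sum_{i\in I}P_i\|\le100$ whenever $|I|\le2r$.

\begin{proof}
Let $s_1,\dots,s_n\in E$ be lifts of the products of $\ell$ terms in Lemma \ref{lem-h}. Here $n=L^\ell$, and we put $r=\lceil(\beta L)^\ell\rceil$. Note that $n/k\to\infty$ and $r/n\to0$ as $\ell\to\infty$. Let $m_i$ be the indicator function of $\{x\in G:h(xs_i)\ge h(x)\}$. By \eqref{eq-h} and symmetry,
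\begin{equation}\label{eq-mask}
\sum_im_i\le r,\qquad\sum_i\rho(s_i)^*(1-m_i)\rho(s_i)\le r.
\end{equation}
For $w_i\in\tor$, define operators on $H\otimes\mathbb C^k$ by
$$T=\sum_iw_im_i\rho(s_i)\otimes P_i,\qquad Z=\sum_iw_i\rho(s_i)\otimes P_i.$$

Write $\lambda_\ell=\lambda\otimes1$ and $c_i=\lambda(g)m_i\lambda(g)^*-m_i$. The function $c_i$ takes values in $\{0,\pm1\}$. By \eqref{eq-mask}, both $\sum_i|c_i|$ and $\sum_i\rho(s_i)^*|c_i|\rho(s_i)$ are at most $2r$. The operator $\lambda_\ell(g)T\lambda_\ell(g)^*-T$ is the product of the row $(|c_i|\otimes P_i)_i$ and the column $(w_ic_i\rho(s_i)\otimes P_i)_i$, each of norm at most $10$. Hence $\|[\lambda_\ell(g),T]\|\le100$ for all $g$.

Using $J$, transfer the invariant state to $\cM'$, and extend it to a state $\omega$ on $B(H)$. Let $\Phi=\omega\otimes\mathrm{tr}$, where $\mathrm{tr}$ is the normalized trace. For $Y\in\lambda_\ell(E)'$, invariance gives $\Phi(Z^*Y)=\Phi(YZ^*)$. Thus
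$$|\Phi(Z^*T)-\Phi(TZ^*)|\le\mathrm{dist}(T,\lambda_\ell(E)')\big(\Phi(Z^*Z)^{1/2}+\Phi(ZZ^*)^{1/2}\big).$$
For random phases we have $\Ex\Phi(Z^*Z)=\Ex\Phi(ZZ^*)=n/k$. By \eqref{eq-mask} we also have $\Ex\Phi(Z^*T)\ge(n-r)/k$ and $\Ex\Phi(TZ^*)\le r/k$. So some choice of phases gives an operator $T=T_\ell$ with
$$\mathrm{dist}(T_\ell,\lambda_\ell(E)')\ge\frac{n-2r}{2\sqrt{nk}}\longrightarrow\infty.$$

Now let
$$\pi(g)=\bigoplus_\ell\begin{bmatrix}\lambda_\ell(g)&\frac{\eps}{100}[\lambda_\ell(g),T_\ell]\\0&\lambda_\ell(g)\end{bmatrix}.$$
This is a $\sigma$-representation with $|\pi|\le1+\eps$. If it were similar to a unitary one, the invariant subspace formed by the first coordinates would have a closed invariant complement. Such a complement is the graph of a bounded operator. Compressing this operator to the summands gives a bounded sequence $(B_\ell)$ with $[\lambda_\ell(g),T_\ell]=[\lambda_\ell(g),B_\ell]$ for all $g$. Then $T_\ell-B_\ell\in\lambda_\ell(E)'$, a contradiction.
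\end{proof}

The next statement is the only one that depends on \cite{OA2}, where it is proved that every bounded unital homomorphism from a unital $C^*$-algebra into $B(\Hi)$ is similar to a $*$-homomorphism.

\begin{cor}
Under the hypotheses of Theorem \ref{thm-Dixmier}, $M_d(G,\sigma)\ne B(G,\sigma)$ for every $d$.
\end{cor}
\begin{proof}
Otherwise all coefficients of the representation $\pi$ above belong to $B(G,\sigma)$. By the uniform boundedness principle, $\pi$ integrates to a bounded homomorphism on the unitization of $C^*(E)$. By \cite{OA2}, $\pi$ is then similar to a unitary representation, a contradiction.
\end{proof}

\begin{rem}
Two questions remain open. First, we do not know whether $M_d(G)=B(G)$ with $d\ge4$ implies amenability for an arbitrary locally compact group without twist. The group in Theorem \ref{thm-example} has a compact open normal subgroup and is therefore inner amenable, so the twist is essential there. Second, we do not know whether $d=3$ always works in Theorem \ref{thm-UB} for discrete groups. Our proof gives $d=3$ when the family in Lemma \ref{lem-h} can be chosen with $\beta<L^{-1/3}$.
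\end{rem}

\end{document}
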